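# On the circuit complexity of arithmetic in large prime fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a prime with $n$ binary digits. The known upper bounds for multiplication in $\mathbb F_P$ come from integer multiplication, and they exceed $n$ by a positive power of $\log n$. We prove that $\mathbb F_P$ always has a redundant representation in which addition and multiplication have Boolean circuits of size $n(\log\log n)^{O(1)}$. It follows that exponentiation modulo $P$, in ordinary binary notation, has circuits of size $n^2(\log\log n)^{O(1)}$. Residues are represented by integral functions on a cover of the projective line in which the point at infinity splits completely.

**Contents**

1. Introduction
2. Covers of the projective line
3. Numerical analytic continuation
4. Arithmetic modulo $P$

## 1. Introduction

Let $P$ be an $n$-bit prime. By the methods of Montgomery [Mon85] and Barrett [Bar87], a multiplication in $\mathbb F_P$ costs a bounded number of multiplications of $n$-bit integers. For the latter problem, Schönhage and Strassen [SS71] obtained the bound $O(n\log n\log\log n)$, and Harvey and van der Hoeven [HH21] obtained $O(n\log n)$. The exponent of $\log n$ was recently brought below $1$ in [Ope26]. The best exponent known to us is that of Zhou's Boolean circuits of size $O(n(\log n)^{1/2+\delta})$, for every $\delta>0$ (see the discussion of Theorem 5.34 in [Tom26]).

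During a long computation in $\mathbb F_P$, the intermediate values need not be written in binary, and much work has gone into other representations. Residue number systems are used for exponentiation in [BS07]. The polynomial modular number systems of Bajard, Imbert and Plantard [BIP05] represent a residue, non-uniquely, by a small element of a ring $\mathbb Z[X]/(E)$ that maps onto $\mathbb F_P$. As far as we know, none of these representations has given a better asymptotic bound than integer multiplication.

It is natural to ask whether some representation removes the power of $\log n$ altogether. We show that this is so for every prime (see §4.4).

**Theorem 1.** *Let $P$ be a prime with $n\ge16$ binary digits. There are a set $\mathcal R$ of binary strings of a common length $n(\log\log n)^{O(1)}$ and a surjection $\mathcal R\to\mathbb F_P$ with the following properties.*

1. *There are Boolean circuits of size $n(\log\log n)^{O(1)}$ computing maps $\mathcal R\times\mathcal R\to\mathcal R$ that induce addition and multiplication on $\mathbb F_P$.*
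2. *Conversion between $\mathcal R$ and binary notation, in either direction, has circuits of size $n^2(\log\log n)^{O(1)}$.*

*The implied constants are absolute.*

The following consequence makes no reference to the representation. Repeated squaring with the integer multiplication circuits above gives $n^2(\log n)^{1/2+\delta}$ for the same problem.

**Theorem 2.** *For $P$ as above, the map $(x,y)\mapsto x^y\bmod P$ on pairs of $n$-bit integers has Boolean circuits of size $n^2(\log\log n)^{O(1)}$.*

Here is a sketch of the proof. We construct a cover of $\mathbb P^1$, of degree $n^{1-o(1)}$ over a small number field, with a fixed set of branch points and with all points above $\infty$ rational. Let $A$ be the ring of functions that are regular away from $\infty$ and have integral Laurent expansions there. A residue is represented by a small element of $A$, stored as a list of short truncated expansions. Multiplication is then carried out separately at each point above $\infty$. The difficulty is to make the product small again.

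For this we must find elements of $A$ close to given data. Over $\mathbb C$, a function with prescribed polar parts can be found in a few rounds of local computations on discs. Integrality is restored by a recursion that halves the pole order and the precision together. Only its last step is global, and that step reduces to a Walsh–Hadamard transform on a small amount of data.

Several ingredients have a history. Curves of large genus were brought into multiplication by Chudnovsky and Chudnovsky [CC88], who counted only the bilinear operations in extensions of a fixed finite field. Serre [Ser83] used the Golod–Shafarevich inequality to produce curves with many points, and covers with a split rational point are studied in [FKV99]. The elementary covers of §2.2 are due to Anderson and Ihara [AI88]. The weighted count in §2.3 is of the kind used by Jaikin-Zapirain for subgroup growth in an appendix to [Ers11]. The iteration in §3.2 is a weighted form of Schwarz's alternating method, and the recursion in §4.1 has the shape of Spielman's encoder [Spi96].

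Our circuits depend on $P$. We do not claim that they can be constructed quickly, and the constants are far too large for practical use. We obtain no new bound for multiplying integers in binary. We also do not know whether the factor $(\log\log n)^{O(1)}$ can be removed.

### Structure of the paper

Section 2 constructs the covers and their integral structure. Section 3 gives circuits for analytic continuation and for prescribing polar parts. Section 4 proves the lifting result, deduces a digit expansion in $A$, and completes the proofs of the main theorems.

### Notation

Logarithms are to base $2$. We may assume that $n$ is large, and we put $\lambda=\log\log n$. We write $x\lesssim y$ for $x\le y\lambda^{O(1)}$. All implied constants are absolute.

Circuits have fan-in two, and the *cost* of a computation is the size of a circuit for it. Complex numbers are stored in fixed point. If $\log b\lesssim1$, then a product of $b$-bit numbers has cost $\lesssim b$.

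Fix once and for all an integer $k$ such that the set $S$ of primes up to $k$ satisfies $\rho:=|S|+1\le k/16$. Let $\mathbb Q_S$ be the maximal pro-$2$ extension of $\mathbb Q$ unramified outside $S\cup\{\infty\}$. Its Galois group $\mathcal G$ has $\rho$ generators. Put $T=\{0,1,\dots,k\}$ and $\Delta=\prod_{j\in T}(t-j)$, and fix $\overline{\mathbb Q}\subset\mathbb C$.

## 2. Covers of the projective line

### 2.1. Pro-2 groups

For a finitely generated pro-$2$ group $F$, let $I_F$ be the augmentation ideal of $\mathbb F_2[[F]]$. Put $D_jF=F\cap(1+I_F^j)$ and $l_j=\dim D_jF/D_{j+1}F$. Thus $D_2F$ is the Frattini subgroup. We recall three standard facts (*cf.* [DDMS99, Chapters 11 and 12] and [Koc02, Chapter 7]).

1. The group $F/D_{j+1}F$ has exponent at most $2j$. If $F$ has $k$ generators then $l_j\le k^j$. If $F$ is free of rank $k\ge2$ then $l_j\ge k^j/2j$.
2. (Jennings) If $F$ is finite, then $\sum_j\dim(I_F^j/I_F^{j+1})x^j=\prod_j(1+x^j)^{l_j}$.
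3. (Fox) Let $F$ be free on $x_1,\dots,x_k$, and write $\gamma-1=\sum_i\partial_i(\gamma)(x_i-1)$. If $\gamma\in D_{j+1}F$ then $\partial_i(\gamma)\in I_F^j$. For a finite quotient $G=F/F_0$ there is an exact sequence of $G$-modules
$$0\to F_0/D_2F_0\xrightarrow{\ \partial\ }\mathbb F_2[G]^k\to I_G\to0.$$

### 2.2. Elementary covers

On a cover of the $t$-line over $\overline{\mathbb Q}$, we call a point *marked* if it lies above $T$. An *elementary cover* is a projective line with a coordinate $\theta$, defined inductively as follows. In length $0$ we take the $t$-line with $\theta=t/(t-1)$. Given an elementary cover and two distinct marked points $\theta=p$ and $\theta=q$, put
$$u=\frac{(\theta-p)(1-q)}{(\theta-q)(1-p)},$$
omitting any factors that involve $\infty$. The cover with coordinate $\sqrt u$ is elementary of length one more. At each stage the points $\theta=0,\infty$ are marked, and $\theta=1$ lies above $t=\infty$.

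The *special values* of an elementary cover are the finite $\theta$-coordinates of its $\overline{\mathbb Q(t)}$-points above $T\cup\{\infty,t\}$. They lie in $\overline{\mathbb Q}[[1/t]]$, and the constant term of a special value is again a special value.

Let $\Omega_i$ be generated over $\mathbb Q(t)$ by the special values of all elementary covers of length at most $i$. It is Galois over $\mathbb Q(t)$. A cover of length $j$ has at most $(k+3)2^j$ special values, so $\Omega_i$ is obtained from $\Omega_{i-1}$ by adjoining $2^{O(i^2)}$ square roots.

Put $z_i=1/(4^it)$. We say that $g\in\Omega_i$ has *size at most $L$* if every conjugate $g'$ of $g$ over $\mathbb Q(t)$ satisfies the following:

- $\Delta^Lg'$ is integral over $\overline{\mathbb Q}[t]$;
- $(k!)^Lg'\in\overline{\mathbb Z}[[z_i]]$;
- $|g'(t)|\le2^L$ for $|t|\ge k+1$.

These bounds add under multiplication and remain valid when $i$ increases. We call $g$ a *unit of size at most $L$* if both $g$ and $g^{-1}$ have size at most $L$.

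**Lemma 2.1.** *Let $\alpha\ne\beta$ be special values of an elementary cover of length $i$, with $\alpha$ marked. Then $\beta-\alpha$ is a unit of size $2^{O(i+1)}$. In particular, so is every nonzero special value.*

*Proof.* The case $i=0$ is immediate. Suppose the bound $L$ holds in length $i$. The identity
$$u(\beta)-u(\alpha)=\frac{(1-q)(p-q)(\beta-\alpha)}{(1-p)(\beta-q)(\alpha-q)}$$
and its limiting cases give the bound $6L$ for the same differences in the coordinate $u$. This includes each nonzero finite $u(\beta)=u(\beta)-u(p)$.

Let $g$ be a unit with constant term $g_0$. Both $g/g_0$ and its inverse have bounded denominators and constant term $1$. By Gauss's lemma they lie in $1+z_i\overline{\mathbb Z}[[z_i]]$, so their square roots lie in $\overline{\mathbb Z}[[z_{i+1}]]$. Hence the nonzero special values of the new cover are units of size at most $6L$.

Now take $\alpha,\beta$ on the new cover. Then $\beta\pm\alpha$ have size at most $6L+1$. Either $\beta-\alpha=2\beta$, or $(\beta-\alpha)^{-1}=(\beta+\alpha)/(\beta^2-\alpha^2)$. In both cases the bound $12L+1$ holds. $\square$

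Let $E_i\subset\Omega_i$ be the number field generated by the constant special values. It is obtained by successive square roots of $S$-units, so $E_i\subset\mathbb Q_S$. By induction, $\Omega_i\subset E_i((1/t))$.

From now on, $F$ is the Galois group of the maximal pro-$2$ extension of $\overline{\mathbb Q}(t)$ unramified outside $T$, viewed inside $\overline{\mathbb Q}((1/t))$. It is free of rank $k$. The next lemma is a quantitative form of a result of [AI88].

**Lemma 2.2.** *An element of $F$ that fixes $\Omega_i$ lies in $D_{i+1}F$.*

*Proof.* An elementary cover $Y$ corresponds to a subgroup $F_Y$, which is free on inertia generators $x_s$ at all marked points but one. The kernel of the quadratic character dual to any $x_s$ is $F_{Y'}$ for an elementary cover $Y'$ of length one more. It suffices to show that if $\gamma\in F_Y\setminus D_{j+1}F_Y$, then $\gamma\notin D_jF_{Y'}$ for some such $Y'$.

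The expansion of $\gamma-1$ in the variables $x_s-1$ contains a word $s_1\cdots s_v$ with $1\le v\le j$. Consider the representation of dimension $v+1$ given by
$$x_s\mapsto1+\sum_{b:\,s_b=s}e_{b,b+1},$$
where the $e_{b,b+1}$ are matrix units. The upper right entry of the image of $\gamma$ is nonzero. On the kernel $F_{Y'}$ of the character dual to $x_{s_1}$, the $(1,2)$ entry vanishes, so $I_{F_{Y'}}^v$ acts as zero. Therefore $\gamma\notin D_jF_{Y'}$. $\square$

It follows that the compositum $\Omega\subset\mathbb Q_S((1/t))$ of $\mathbb Q_S$ and all the $\Omega_i$ has Galois group $F\rtimes\mathcal G$ over $\mathbb Q(t)$, where $\mathcal G$ acts on coefficients.

### 2.3. Split covers

**Proposition 2.3.** *There are integers $\ell,d\ge1$ and a totally imaginary Galois number field $K\subset\mathbb Q_S$ such that $\ell$, $\log d$, $\log[K:\mathbb Q]$ and the exponent of $\operatorname{Gal}(K/\mathbb Q)$ are all $\lesssim1$, and the following holds. For each integer $0\le r\le\log n$ there is a field $K(t)\subset M\subset K\Omega_\ell$, of degree $m=2^rd$ over $K(t)$, such that:*

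1. *there are $m$ distinct $K(t)$-embeddings $M\to K((1/t))$;*
2. *the ramification indices of $M/K(t)$ are $\lesssim1$;*
3. *$\operatorname{Aut}(M/K(t))$ contains $(\mathbb Z/2)^r$.*

*Proof.* Put $\nu=\lceil\log\lambda\rceil\ge2$, and let $K$ be the fixed field of $D_\nu\mathcal G$. It contains $\sqrt{-1}$. Put $F_0=D_{\nu+1}F$, $G=F/F_0$, $d=|G|$ and $\ell=1+\nu\log d$. The stated bounds follow from §2.1(1).

The series $\sqrt{(t-j)/t}$ have rational coefficients, so $\mathcal G$ acts trivially on $F/D_2F$. Hence $I_{\mathcal G}$ maps $I_F^j$ into $I_F^{j+1}$, and
$$\sigma(x_i)x_i^{-1}\in D_{j+1}F\qquad\text{for }\sigma\in D_j\mathcal G.$$
Let $\sigma$ run through lifts of bases of $D_j\mathcal G/D_{j+1}\mathcal G$ for all $j\ge\nu$. Let $F_1\subset F_0$ be the closed normal subgroup of $F$ generated by the resulting elements. There are at most $k\rho^j$ of them for each $j$.

The map $F\to F/F_1$ is invariant under $D_\nu\mathcal G$. It therefore extends to a homomorphism on $F\rtimes D_\nu\mathcal G$ that kills the second factor. Thus $F/F_1$ is the group of a Galois extension of $K(t)$ contained in $K((1/t))$.

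We claim that $\dim F_0/F_1D_2F_0\ge\log n$. Put $x=4/k$. For a finite-dimensional filtered space $V=V^0\supset V^1\supset\cdots$, define
$$\operatorname{wt}V=\sum_jx^j\dim V^j/V^{j+1}=(1-x)\sum_jx^j\dim V/V^{j+1}.$$
This is additive for a subspace and its quotient with the induced filtrations. By the second formula, it does not increase under filtered surjections.

Let $\omega=\operatorname{wt}\mathbb F_2[G]$ for the $I_G$-adic filtration, and shift that filtration by one on $\mathbb F_2[G]^k$. The Fox sequence gives $\operatorname{wt}(F_0/D_2F_0)=kx\omega-(\omega-1)\ge3\omega$. The image of $F_1$ in this module has weight at most
$$\sum_{j\ge2}k\rho^jx^{j+1}\omega\le\omega/3.$$
By Jennings' formula, the quotient has dimension at least
$$\omega\ge(1+x^\nu)^{k^\nu/2\nu}\ge2^{4^\nu/2\nu}\ge2^{2^\nu}\ge\log n.$$

Choose a subgroup $F'$ of index $2^r$ in $F_0$ containing $F_1D_2F_0$, and let $M$ correspond to $F'/F_1$. Properties (1) and (3) are clear. Property (2) holds because $F/D_2F_0$ has exponent at most $4\nu$.

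Finally, Jennings' formula gives $I_G^\ell=0$, so $D_{\ell+1}F\subset D_2F_0$ by §2.1(3). Suppose that $\gamma\sigma\in F\rtimes\mathcal G$ fixes $K\Omega_\ell$. Then $\sigma$ fixes $KE_\ell$, hence also $\Omega_\ell$ and $M$. So $\gamma$ fixes $\Omega_\ell$, and $\gamma\in F'$ by Lemma 2.2. This proves $M\subset K\Omega_\ell$. $\square$

### 2.4. Integral structures

We choose $r$ in §4.3. Until then, all bounds are uniform in $r$. Put
$$z=z_\ell,\qquad\mathcal O=\mathcal O_K,\qquad W=m[K:\mathbb Q].$$
The algebra $K_{\mathbb R}=K\otimes\mathbb R$ is a product of copies of $\mathbb C$, and we give it the maximum norm.

We call the $m$ embeddings of Proposition 2.3 *sheets*. They embed $M$ in $\mathbb L=K_{\mathbb R}((z))^m$, and the trace of $M/K(t)$ extends to the sum of components $\operatorname{Tr}$ on $\mathbb L$. Let $\mathcal A\subset\mathbb L$ be the real span of the integral closure of $K[t]$ in $M$, and put
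$$\mathbb L_{\mathcal O}=\mathcal O((z))^m,\qquad A=\mathcal A\cap\mathbb L_{\mathcal O}\subset M.$$

For $\phi\in\mathbb L$, let $\deg\phi$ be the largest $j$ such that $z^{-j}$ occurs in $\phi$. Let $\|\phi\|_a$ be the largest norm of a coefficient of $\phi\bmod z^a$. For $g\in\mathcal A$, let $|g|$ be the supremum norm above the circle $|t|=k+1$, taken over all sheets and complex embeddings.

If $g\in\mathcal A$ and $\deg g\le a$ with $a\ge1$, then
$$\|g\|_a\le2^{O(\ell a)}|g|,\qquad|g|\le2^{O(\ell a)}\|g\|_1.\tag{2.1}$$
The first bound is Cauchy's estimate. For the second, let $\Phi\le2^{O(\ell a)}\|g\|_1$ bound the polynomials $g\bmod z$ on $|t|\le2(k+1)$. Schwarz's lemma on each sheet bounds $g$ above $|t|=2(k+1)$ by $\Phi+\frac12(|g|+\Phi)$. The maximum principle then gives $|g|\le3\Phi$.

**Lemma 2.4.** *There is an integer $c\ge\max(d,[K:\mathbb Q],\log n)$, independent of $r$, with $\log c\lesssim1$ and the following properties.*

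1. *There is a family of at most $2^c$ pairs $(x,y)\in A^2$, permuted by $(\mathbb Z/2)^r$, with $\deg x,\deg y\le c/2$ and $|x|,|y|\le2^c$, such that*
$$\sum x\operatorname{Tr}(y\phi)=\kappa\phi\qquad\text{for all }\phi\in\mathbb L.$$
*Here $\kappa\in\mathbb Z[1/z]$ is a power of $\Delta$ times a product of primes in $S$. It has degree at most $c$, and the absolute values of its coefficients sum to at most $2^c$.*
2. *There is a lattice $\Lambda\subset\mathcal O$ of index $D\le2^c$ with a basis as follows. The change of coordinates between this basis and the complex embeddings has norm at most $2^c/4D$ in either direction. It is a product of $\log[K:\mathbb Q]$ matrices of norm at most $2^c$ with two nonzero entries per row.*

*Proof.* (1) The field $\widetilde M=K\Omega_\ell$ is obtained from $K(t)$ by $s\le2^{O(\ell^2)}$ quadratic steps. Each step adjoins a special value $\theta_j$ whose square lies in the preceding field. For one step we have $2\phi=\operatorname{tr}\phi+\theta_j\operatorname{tr}(\theta_j^{-1}\phi)$. Hence
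$$2^s\phi=\sum_{e\in\{0,1\}^s}\theta^e\operatorname{Tr}_{\widetilde M/K(t)}(\theta^{-e}\phi)\qquad\text{for }\phi\in\widetilde M.$$

By Lemma 2.1, the monomials $\theta^e$ are units of size at most $L=2^{O(\ell^2)}$. Put $\kappa_0=(k!\,4^{\ell(k+1)}\Delta)^L$ and
$$x_e=\kappa_0\operatorname{Tr}_{\widetilde M/M}\theta^e,\qquad y_e=\kappa_0\operatorname{Tr}_{\widetilde M/M}\theta^{-e}.$$
These lie in $A$, and their degrees and logarithmic norms are at most $2^{O(\ell^2)}$. Taking the trace to $M$ gives the required identity for $\phi\in M$, with $\kappa=2^s[\widetilde M:M]\kappa_0^2$. It extends to $\mathbb L$ by linearity. Finally, replace the family by all its translates under $(\mathbb Z/2)^r$. This multiplies $\kappa$ by $2^r\le n$.

(2) Choose a tower of quadratic extensions $\mathbb Q=K_0\subset\dots\subset K_v=K$. Since $S$ is fixed, Hensel's bound on the different gives $\log|\operatorname{disc}K_i|\le[K:\mathbb Q]^{O(1)}$. All successive minima of $\mathcal O_{K_i}$ are at least $1$. By Minkowski's second theorem, $K_i$ therefore has a basis of integers whose conjugates are bounded by $|\operatorname{disc}K_i|^{1/2}$.

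Take such an integer outside $K_{i-1}$ and subtract its conjugate over $K_{i-1}$. This gives an integer $\beta_i$ with $K_i=K_{i-1}(\beta_i)$ and $\beta_i^2\in K_{i-1}$. Its norm is a nonzero rational integer, so its conjugates are also bounded below.

Let $\Lambda$ be spanned by the squarefree monomials in the $\beta_i$. Its index is bounded by Hadamard's inequality. The formula $\sigma(x)\pm\sigma(\beta_i)\sigma(y)$ for the conjugates of $x+\beta_iy$ gives the factorisation. The logarithms of all these bounds are $[K:\mathbb Q]^{O(1)}$. $\square$

We store elements of $\mathcal O$ exactly, by their integer coordinates in $D^{-1}\Lambda$. Part (2) provides two operations. We can *round* an element of $K_{\mathbb R}$ to an element of $\mathcal O$ at distance at most $2^c$. We can also *recognise* an element of $\mathcal O$ from an approximation with error at most $2^{-c}$. On $b$-bit numbers, with $b\ge c$ and $\log b\lesssim1$, each has cost $\lesssim b[K:\mathbb Q]$, as does the computation of the complex embeddings.

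Let $\lfloor\,\cdot\,\rfloor$ discard the positive powers of $z$, and define
$$\Pi\phi=\sum x\lfloor\operatorname{Tr}(y\phi)\rfloor.$$
This operator commutes with $(\mathbb Z/2)^r$, depends only on $\phi\bmod z^c$, and raises degrees by at most $c$. Since $\operatorname{Tr}\mathcal A\subset K_{\mathbb R}[t]$, we have
$$\Pi\mathbb L\subset\mathcal A,\qquad\Pi\mathbb L_{\mathcal O}\subset A,\qquad\Pi|_{\mathcal A}=\kappa,\qquad\deg(\kappa\phi-\Pi\phi)<c.\tag{2.2}$$
If $\deg\phi\le a$ and $a\ge c$, then Cauchy's estimate for the elements $y$ gives
$$|\Pi\phi|\le2^{O(\ell a)}\|\phi\|_c.\tag{2.3}$$

## 3. Numerical analytic continuation

In this section $a\ge c$ is an integer with $\log a\lesssim1$. All numbers have $\lesssim a$ bits on each side of the binary point. We call a computation *fast* if its cost is $\lesssim Wa^2$.

### 3.1. Structured matrices

We recall the following result of Kirrinnis [Kir98], in the form given in [KS13, Theorems 3 and 9].

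**Theorem 3.1.** *Consider complex polynomials of degree at most $N$ with coefficients bounded by $2^b$. Up to error $2^{-b}$, one can multiply two of them, or evaluate one at $N$ points of bounded absolute value, in $N(N+b)\log^{O(1)}(N+b)$ bit operations.*

The passage to circuits costs a further logarithmic factor [PF79].

**Corollary 3.2.** *Let $N,b\lesssim a$, and let $x_i,y_j$ be bounded complex numbers with $|x_i-y_j|^{-1}\lesssim1$. The matrices $(x_i^j)$, $(x_j^i)$ and $(1/(x_i-y_j))$, of size at most $N$, can be applied to a vector with error $2^{-b}$ at cost $\lesssim a^2$.*

*Proof.* The first matrix is multipoint evaluation. For the third, write $\sum_jv_j/(X-y_j)=f/g$ with $g=\prod_j(X-y_j)$. Compute $f$ by a balanced tree of polynomial products, evaluate it at the $x_i$, and multiply by the constants $g(x_i)^{-1}$, which are at most $\lambda^{O(N)}$.

For the second, the outputs are the Taylor coefficients of $\sum_jv_j/(1-x_jX)$. Compute the numerator in the same way, and multiply it by the fixed series $\prod_j(1-x_jX)^{-1}$, whose first $N$ coefficients are at most $2^{O(N)}$. In each case $\lesssim a$ bits of working precision suffice. $\square$

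### 3.2. Continuation

For $w\in\mathcal A$ with $\deg w\le200a$, let $w^-$ be the vector of coefficients of $z^j$ for $-200a\le j<a$. Let $w^+$ be the vector of coefficients for $a\le j<200a$. We use the maximum norm on these vectors.

**Proposition 3.3.** *For each $b\lesssim a$ there is a matrix $\Xi$ over $K_{\mathbb R}$ such that*
$$\|w^+-\Xi w^-\|\le2^{-b}\|w^-\|$$
*for all such $w$. Its entries are at most $2^{O(\ell a)}$, independently of $b$. Multiplication by $\Xi$ and by its transpose is fast.*

*Proof.* We treat each complex embedding of $K$ separately, so that $M$ defines a compact Riemann surface of degree $m$ over the $t$-sphere. For $p\in\mathbb C$ put
$$\xi_p=\frac{t-p}{1+\bar pt},\qquad\omega_p=\frac{1+\bar pt}{\sqrt{1+|p|^2}},$$
and put $\xi_\infty=1/t$ and $\omega_\infty=t$. In all cases
$$1+|t|^2=|\omega_p|^2(1+|\xi_p|^2).\tag{3.1}$$

By compactness, there are finitely many centres $p$ and radii $r_p$, depending only on $k$, with two properties. The discs $|\xi_p|<r_p/2$ cover the sphere, and the disc $|\xi_p|\le2r_p$ meets $T\cup\{\infty\}$ at most in its centre.

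Each component above one of the larger discs has a coordinate $v$ with $v^e=\xi_p/r_p$, where $e\le e_0\lesssim1$. There are $O(m)$ components. Let $N\ge400a$, and call the points $v^N=1$ the *nodes* of the component. Assign each node $x$ to a component in which $|v(x)|\le2^{-1/e}$.

If $f$ is holomorphic on $|v|\le2^{1/e}$, then
$$\Big|f(x)-\frac1N\sum_{\zeta^N=1}\frac{f(\zeta)}{1-v(x)/\zeta}\Big|\le10e\,2^{-N/e}\sup|f|.\tag{3.2}$$
Indeed, the average sends $v^j$ to $v(x)^{j\bmod N}/(1-v(x)^N)$. The $j$-th Taylor coefficient of $f$ is at most $2^{-j/e}\sup|f|$, and $1-2^{-1/e}\ge1/2e$.

Apply (3.2) to $f=\omega_p^aw$ when $p$ is finite. When $p=\infty$, apply it to $f=t^a(w-(w\bmod z^a))$. These functions are holomorphic, and they are bounded by $2^{O(\ell a)}\|w^-\|$ by (2.1) and the maximum principle. Let $X$ be the vector of values of $(1+|t|^2)^{a/2}w$ at all nodes. We obtain
$$X=\Theta X+\Psi w^-+\varepsilon,\qquad\|\varepsilon\|\le2^{O(\ell a)-N/e_0}\|w^-\|.$$
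Here $\Psi$ collects the terms coming from $w\bmod z^a$. The nodes lie above a fixed compact subset of $\mathbb C$, so $\|\Psi\|\le2^{O(\ell a)}$. By (3.1), the absolute row sums of $\Theta$ are at most
$$2e_0\max_p\Big(\frac{1+r_p^2/4}{1+r_p^2}\Big)^{a/2}\le2^{-\delta a}$$
for an absolute constant $\delta>0$. Consequently
$$\Big\|X-\sum_{i<I}\Theta^i\Psi w^-\Big\|\le2^{O(\ell a)}\big(2^{-\delta aI}+2^{-N/e_0}\big)\|w^-\|.$$

On each component above $\infty$, the function $t^{-200a}w$ is holomorphic for $|v|\le2$. A discrete Fourier transform of its values at the nodes, followed by rescaling, gives $w^+$ with error $2^{O(\ell a)-N}\|w^-\|$. This last map has norm at most $2^{O(\ell a)}$. Let $\Xi$ be its composite with $\sum_{i<I}\Theta^i\Psi$. The required accuracy holds for some $N\lesssim a$ and $I\lesssim1$.

Up to diagonal factors and fixed wiring, $\Theta$ consists of $O(m)$ Cauchy matrices of size at most $N$, with separation at least $1/2e_0$. The other maps are built in the same way from Cauchy and Vandermonde matrices. Corollary 3.2 applies to all these blocks and to their transposes. There are $\lesssim1$ stages, each of logarithmic norm $\lesssim a$, so $\lesssim a$ bits of working precision suffice. $\square$

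### 3.3. Polar parts

Fix an integer $h=C\ell$, with $C$ a large absolute constant. We choose $C$ so that the factors $2^{O(\ell a)}$ in (2.1), (2.3) and the next proof are at most $2^{ha}$, for degrees and truncation orders up to $200a$.

**Corollary 3.4.** *Suppose that $a\ge2c$.*

1. *Let $w\in\mathcal A$ have degree at most $200a$. Then $|w|$ and $\|w\|_{200a}$ are at most $2^{ha}\|w\|_a$. Given $w\bmod z^a$ with error $\epsilon$, a fast computation gives $w\bmod z^{200a}$ with error $2^{ha}\epsilon$.*
2. *Let $\phi\in\mathbb L$ have degree at most $90a$. There is $g\in\mathcal A$ with $\deg(\phi-g)\le a$ and $\|g\|_{2a}\le2^{ha}\|\phi\|_0$. Given the polar part of $\phi$ with error $\epsilon$, a fast computation gives such a $g$ modulo $z^{2a}$ with error $2^{ha}\epsilon$.*

*Proof.* Part (1) follows from (2.1) and Proposition 3.3.

For (2), work in one complex embedding, and let $\Xi$ be given by Proposition 3.3 for $a'=a-k$. For $a'\le j<200a'$, let $\psi_j$ be the coefficient of $z^{1-j}$ in $\phi/\Delta$. Division by $\Delta$ is fast and increases norms by a factor at most $2^{O(\ell a)}$.

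The functional $w^-\mapsto\langle w^+-\Xi w^-,\psi\rangle$ is defined on the subspace of vectors $w^-$ that actually occur. Its norm is at most $2^{-b}\|\psi\|_{\ell^1}$. By the Hahn–Banach theorem, it equals $\langle w^-,\varepsilon\rangle$ for a vector $\varepsilon$ with $\|\varepsilon\|_{\ell^1}\le2^{-b}\|\psi\|_{\ell^1}$. Put
$$\eta=\sum_{a'\le j<200a'}\psi_jz^{1-j}-\sum_{-200a'\le j<a'}(\Xi^{\mathsf t}\psi+\varepsilon)_jz^{1-j}.$$
For every $w\in\mathcal A$ of degree at most $200a'$, the coefficient of $z$ in $\operatorname{Tr}(w\eta)$ vanishes. In other words, the residues of $w\eta\,dt$ above $\infty$ sum to zero.

By Serre duality, $\eta\,dt$ agrees modulo $z^{200a'}dz$ with a differential $\tilde\eta\,dt$ that is holomorphic away from $\infty$. The differential $dt/\Delta$ has no zeros above the finite plane, so $g=\Delta\tilde\eta$ lies in $\mathcal A$. Moreover, $\deg(\phi-g)\le(a'-2)+(k+1)\le a$. The norm bound follows from the bound for $\Xi$. To compute $g$, take $b$ large enough that $\varepsilon$ may be omitted. $\square$

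## 4. Arithmetic modulo $P$

### 4.1. Lifting

Let $a_0$ be the power of two with $8c\le a_0<16c$.

**Proposition 4.1.** *Let $a\ge a_0$ be a power of two with $\log a\lesssim1$, and let $a/2\le a_1\le a$. Suppose that*
$$\phi\in\mathbb L_{\mathcal O}+\mathcal A,\qquad\deg\phi\le a_1,\qquad\log\|\phi\|_a\lesssim a.$$
*Given $\phi\bmod z^a$ with error $2^{-2ha}$, a circuit of size $\lesssim W(a^2+c^{O(1)})$ computes $\kappa\phi-w\bmod z^{a/2}$ exactly, for some $w\in\mathcal A$ satisfying*
$$\kappa\phi-w\in\mathbb L_{\mathcal O},\qquad\deg w\le a_1+c,\qquad\|w\|_{a/2}\le2^{2ha}.$$

*Proof.* Round the coefficients of $\phi\bmod z^a$ and subtract the result. This changes $\phi$ by a known element of $\mathbb L_{\mathcal O}$. We may therefore assume that $\|\phi\|_a\le2^c$ and that $\phi$ is known with error $2^{1-2ha}$. We proceed by induction on $a$.

Suppose that $a=a_0$, and take $w=\Pi\phi$. By (2.2), the operator $\kappa-\Pi$ kills $\mathcal A$ and preserves $\mathbb L_{\mathcal O}$, so $\kappa\phi-w\in\mathbb L_{\mathcal O}$. The bounds follow from (2.1) and (2.3).

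The map from $\phi\bmod z^a$ to $w\bmod z^{a/2}$ commutes with $(\mathbb Z/2)^r$, which permutes the sheets freely. In each complex embedding, the Walsh–Hadamard transform splits it into $2^r$ blocks of size $O(cd)$. The transform has $r\le c$ stages, and $O(hc)$ bits of precision suffice. So we can compute $w$ and recognise the coefficients of $\kappa\phi-w$ at cost $Wc^{O(1)}$.

Now suppose that $a>a_0$. Corollary 3.4(2), with parameter $a/2$, gives $g\in\mathcal A$ such that
$$\phi'=\phi-g,\qquad\deg\phi'\le a/2,\qquad\|g\|_a\le2^{ha/2+c}.$$
We know $\phi'\bmod z^a$ with error at most $2^{-ha}$. One recursive call, with parameter $a/2$, returns $\kappa\phi'-w'\bmod z^{a/4}$. Here $w'\in\mathcal A$ has degree at most $a/2+c$ and satisfies $\|w'\|_{a/4}\le2^{ha}$.

Subtracting this output from $\kappa\phi'$ gives $w'\bmod z^{a/4}$ with error $2^{c+1-ha}$. Corollary 3.4(1), with parameter $a/4$, then gives $w'\bmod z^{a/2}$ with error $2^{c+1-3ha/4}$. We now know $\kappa\phi'-w'\bmod z^{a/2}$ with error less than $2^{-c}$, and we recognise its coefficients exactly.

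Put $w=w'+\kappa g$. Then $\kappa\phi-w=\kappa\phi'-w'$ and $\deg w\le a_1+c$. Also
$$\|w\|_{a/2}\le2^{5ha/4}+2^{ha/2+2c}\le2^{2ha}.$$
Apart from the recursive call, the cost is $\lesssim Wa^2$. This bound is uniform through the recursion, so the costs form a geometric series. $\square$

### 4.2. Digit expansions

From now on, fix a power of two $a\ge c^2$ with $\log a\lesssim1$, so large that $a^2$ exceeds the term $c^{O(1)}$ above. This choice does not depend on $r$. Put
$$A_j=\{g\in A:\deg g\le ja,\ |g|\le2^{jha}\}.$$
Then $A_iA_j\subset A_{i+j}$. Since $|\kappa|\le2^{O(\ell c)}$, any fixed power of $\kappa$ lies in $A_1$ when $n$ is large.

We store $g\in A$ as the exact truncation $g\bmod z^a$, which determines $g$ by (2.1). Suppose that $\deg g\le90a$ and $\log|g|=O(ha)$. Corollary 3.4(1) and recognition then recover $g\bmod z^{100a}$ exactly, even from $g\bmod z^{a/2}$. It follows that sums and products within these bounds are fast. For a product, we multiply the truncated series approximately on each sheet and in each embedding, and then recognise the coefficients.

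**Proposition 4.2.** *There is an absolute constant $J$ such that, given $g\in A_{34}$, a fast computation gives elements $g_{ij}\in A_{11}$ with*
$$\kappa^{34+J}g=\sum_{i=0}^{34}\sum_{j=0}^Jz^{-ia}2^{jha}g_{ij}.$$

*Proof.* We first reduce the degree. Put $\phi=z^ag\in\mathbb L_{\mathcal O}$. Corollary 3.4(2) gives $g'\in\mathcal A$ with $\deg(\phi-g')\le a$. Proposition 4.1 then gives
$$\psi=\kappa(\phi-g')-w\in\mathbb L_{\mathcal O},\qquad\deg\psi\le a+c.$$
The element $q=\kappa\phi-\psi=\kappa g'+w$ lies in both $\mathbb L_{\mathcal O}$ and $\mathcal A$. So $q\in A$, and we know it exactly modulo $z^{a/2}$. We have
$$\kappa g=z^{-a}q+z^{-a}\psi,\qquad\deg q\le\max(\deg g-a,a)+c.$$
The remainder $z^{-a}\psi$ lies in $A$ and has degree at most $2a+c$. Repeat this on the successive quotients, for $34$ steps in all. We obtain
$$\kappa^{34}g=\sum_{i=0}^{34}z^{-ia}g_i,\qquad g_i\in A,\quad\deg g_i\le2a+34c,\quad|g_i|\le2^{O(ha)}.$$

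We next reduce the norm. Let $f\in A$ have degree at most $2a+O(c)$ and $\log|f|=O(ha)$. Apply Proposition 4.1, with parameter $4a$, to $2^{-ha}f\in\mathcal A$. This gives $q=2^{-ha}\kappa f-w\in A$, where $|w|\le2^{9ha}$ by Corollary 3.4(1). Thus
$$\kappa f=2^{ha}q+2^{ha}w,\qquad|q|\le2^{-ha/2}|f|+2^{9ha}.$$
The remainder $2^{ha}w$ lies in $A$ and has norm at most $2^{10ha}$. The degree bound increases by $c$.

Starting from each $g_i$, a bounded number $J$ of these steps leaves a quotient of norm at most $2^{10ha}$. All degrees stay below $4a$. Each $g_{ij}$ is a remainder or a final quotient, multiplied by a bounded power of $\kappa$, so it lies in $A_{11}$. $\square$

### 4.3. Specialisation at $P$

Let $\mathfrak P$ be a prime of $K$ above $P$, with residue field $\mathbb F_Q$. The exponent bound in Proposition 2.3 gives $\log Q\lesssim n$. Since $d[K:\mathbb Q]a^2=n^{o(1)}$, we can choose $r\ge0$ so that
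$$Wa^2\le\log Q<2Wa^2.$$
Then $r\le\log n$, as required. Every fast computation now has cost $\lesssim n$.

We use the following sum-product theorem.

**Theorem 4.3** ([HI08, Theorem 1.1]). *If $B\subset\mathbb F_Q$ and $|B|>Q^{3/4}$, then every nonzero element of $\mathbb F_Q$ has the form $b_1b_2+b_3b_4$ with all $b_i\in B$.*

**Proposition 4.4.** *There is a ring homomorphism $\chi:A\to\mathbb F_Q$ with $\chi(\kappa)\ne0$ and $\chi(A_5)=\mathbb F_Q$.*

*Proof.* Let $\mathcal C$ be the normalisation of $\mathbb P^1_{\mathcal O_{\mathfrak P}}$ in $M$, where $\mathcal O_{\mathfrak P}$ is the localisation. The characteristic polynomial of $g\in A$ has coefficients in $K[t]\cap\mathcal O((z))=\mathcal O[1/z]$. So $g$ is regular on $\mathcal C$ away from $\infty$.

By the same argument and Lemma 2.1, the nonzero special values and their inverses are integral over $\mathbb Z[1/k!][t,1/\Delta]$. Thus $K\Omega_\ell$ is built from square roots of units, and $\mathcal C$ is unramified over the generic point of the special fibre. The sections in $T$ are disjoint, and the ramification along them is tame. By purity and Abhyankar's lemma [SGA1, Exposés X and XIII], $\mathcal C$ is smooth over $\mathcal O_{\mathfrak P}$.

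The generic fibre is geometrically connected because it has a rational point, and so the special fibre is geometrically connected too. Its genus is at most $km$. By Weil's bound it has at least $Q-2km\sqrt Q$ rational points.

Put $U=\lceil Q^{4/(5Wa)}\rceil\le2^{2a}$. Consider the elements
$$\phi=\sum_{j=c}^{c+a-1}\phi_jz^{-j},\qquad\phi_j\in\Lambda^m,$$
whose $Wa$ integer coordinates lie in $[0,U)$. By the last assertion of (2.2), $\Pi$ is injective on them. Their image $B$ lies in $A_2$ by (2.3), and
$$|B|\ge Q^{4/5},\qquad|B-B|\le(2U)^{Wa}\le Q^{4/5+2/a}.$$

A nonzero element of $B-B$ has a nonzero coefficient modulo $z$, by (2.1). The absolute norm of this coefficient is at most $2^{O(ha)[K:\mathbb Q]}<P$. Hence the element has nonzero reduction on the special fibre, where it has at most $2am$ zeros.

Exclude all these zeros, together with the points above $T\cup\{\infty\}$. This removes at most $2amQ^{4/5+2/a}+(k+2)m$ points, so a rational point remains. Let $\chi$ be evaluation at that point. Then $\chi(\kappa)\ne0$, and $\chi$ is injective on $B$. Since $BB+BB\subset A_5$, Theorem 4.3 completes the proof. $\square$

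### 4.4. Proofs of the main theorems

*Proof of Theorem 1.* Let $\mathcal R$ consist of the stored forms of the elements $g\in A_{17}$ with $\chi(g)\in\mathbb F_P$. It maps onto $\mathbb F_P$ by Proposition 4.4. A stored form consists of $18Wa$ integers of $O(ha)$ bits, so its length is $\lesssim n$.

Using Proposition 4.4, fix elements $s_{ij}\in A_5$ with
$$\chi(s_{ij})=\chi(\kappa)^{-34-J}\chi(z^{-ia}2^{jha}).$$
Given two members of $\mathcal R$, compute their sum or product $g\in A_{34}$. Apply Proposition 4.2 and return
$$g'=\sum_{i,j}s_{ij}g_{ij}.$$
This is a sum of boundedly many elements of $A_{16}$, so $g'\in A_{17}$. It satisfies $\chi(g')=\chi(g)$. Every step is fast, which proves (1).

To convert from binary, use Horner's rule with fixed representatives of $0$ and $1$. This takes $O(n)$ additions in $\mathcal R$.

For the opposite conversion, write $Dg\bmod z^a=\sum_in_ie_i$. Here the $n_i$ are the stored integers and the $e_i\in\mathbb L_{\mathcal O}$ are fixed. By (2.2),
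$$D\chi(\kappa)\chi(g)=\sum_in_i\chi(\Pi e_i).$$
Since $D<P$, this expresses $\chi(g)$ as a fixed linear combination of the stored bits. Apply an $\mathbb F_P$-linear projection $\mathbb F_Q\to\mathbb F_P$ to its coefficients. The resulting sum takes $\lesssim n$ additions modulo $P$, each of cost $O(n)$. This proves (2). $\square$

*Proof of Theorem 2.* Convert $x$ to $\mathcal R$. Repeated squaring uses at most $2n$ multiplications in $\mathcal R$ and $n$ selections controlled by the bits of $y$. Then convert back to binary. By Theorem 1, the total size is $n^2(\log\log n)^{O(1)}$. $\square$

The same argument applies to any arithmetic computation.

**Corollary 4.5.** *A division-free arithmetic circuit over $\mathbb F_P$ with $s$ gates and $u$ inputs and outputs is simulated, in binary notation, by a Boolean circuit of size $(s+un)\,n(\log\log n)^{O(1)}$.*
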